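\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dvol}{d\mathrm{vol}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lb}{\underline{L}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}

\title{The $C^0$ Formulation of Strong Cosmic Censorship\\ for $T^2$-Symmetric Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $C^0$ formulation of strong cosmic censorship asserts that generic solutions of the Einstein equations have no extension with a continuous metric. Vacuum cosmologies with $T^2$ symmetry and nonzero twist are expected to have oscillatory singularities, and for them the conjecture has been a long-standing problem even in its $C^2$ formulation. We prove the $C^0$ formulation in this class. Every $T^2$-symmetric vacuum development on $T^3$ with nonzero twist, other than flat Kasner, is $C^0$-inextendible. We also obtain $C^0$-inextendibility for open and dense sets of data in the presence of a positive cosmological constant, of collisionless matter, or of both. No smallness or asymptotic behavior is assumed, and the extensions need not have any symmetry.
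\end{abstract}

\section{Introduction}

Initial data for the Einstein equations determine a unique maximal globally hyperbolic development. If this development can be continued to a larger spacetime, the data no longer predict what happens to every observer. Penrose proposed that this occurs only in exceptional cases. The strength of the proposal depends on how rough a continuation one admits, and we will be concerned with the following version.

\smallskip
\noindent
{\bf Strong cosmic censorship, $C^0$ formulation:} {\it For generic initial data, the maximal globally hyperbolic development is not isometric to a proper open subset of any connected Lorentzian manifold with continuous metric.}
\smallskip

The work of Dafermos and Luk \cite{DL} shows that this is too much to ask of rotating black holes. In cosmology, the conjecture has mostly been studied for $C^2$ extensions and within symmetry classes. A basic class consists of the spacetimes with spatial topology $T^3$ which are invariant under an action of $T^2$. In vacuum these carry two constants, the twist constants, which vanish precisely for the Gowdy spacetimes. For the latter, the $C^2$ formulation was proved by Chru\'sciel, Isenberg and Moncrief \cite{CIM} in the polarized case and by Ringstr\"om \cite{RingGowdy} in general, by determining the asymptotics at the singularity. When the twist is nonzero, the singularity is expected to oscillate indefinitely \cite{BIW}, and no such description is available. Dafermos and Rendall \cite{DR} avoided this difficulty by adding collisionless matter, and proved the $C^2$ formulation for the $T^2$-symmetric Einstein--Vlasov system. Smulevici \cite{Sm08} extended their theorem to $\Lambda>0$. That method needs both the matter and the continuity of the curvature \cite[Sections 1 and 8]{DR}. The vacuum problem is listed as open in \cite[Section 10]{Sm11} and, recently, in \cite[Section 1.4]{LL}.

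The study of $C^0$-inextendibility without restrictions on the extension began with Sbierski's theorem for the Schwarzschild spacetime \cite{Sb1,Sb2}. Timelike completeness is now known to be an obstruction \cite{GLS,MS}. Among incomplete spacetimes, there are results for certain FLRW models \cite{Sb3,Ling}, for Kasner \cite{Mie}, and for several families of black holes \cite{Mos,Gun1,Gun2,MSS}. These rely on a prescribed form of the metric near the singularity. For a class of inhomogeneous singularities, Chru\'sciel and Klinger \cite{CK} obtained restrictions on the boundary of a $C^0$-extension, which leave open the possibility of a null boundary.

In this paper we prove that \emph{for every $\Lambda\ge0$, in vacuum or with collisionless matter, an open and dense set of $T^2$-symmetric data on $T^3$ have $C^0$-inextendible developments.} The conditions on the data are explicit; see Theorem \ref{main} and Corollary \ref{generic}. In Section \ref{charts} we collect the facts about continuous extensions that we need. In Section \ref{geometry} we introduce a monotone integral $\beta(t)$, where $t$ is the area of the orbits, and we rule out extensions in the expanding direction. In Section \ref{bang} we show, using only energy conditions, that an extension through $t=0$ requires $\beta(0^+)>0$. In Section \ref{vacuum} we prove that $\beta(0^+)=0$ in vacuum with twist. For this we need not follow the oscillations. We only have to exclude convergence to the flat Kasner state. Section \ref{vlasov} treats collisionless matter, and the last section assembles the results.

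\section{Boundary Charts and Causal Homotopies}\label{charts}

In this section we recall the local structure of the boundary of a spacetime within a $C^0$-extension, and prove two lemmas which keep curves from escaping a chart at the boundary.

\subsection{Boundary Charts}

Spacetimes are smooth, connected, time-oriented and four-dimensional. A {\bf\emph{$C^0$-extension}} of $(M,g)$ is a smooth isometric embedding of $M$ as a proper open subset of a connected manifold $M_\ext$ with a continuous Lorentzian metric. Nothing else is required of $M_\ext$. We use the following notions from Galloway and Ling \cite{GL}.

\begin{Def}
{\rm The {\bf\emph{future boundary}} $\pd^+M$ consists of those points of $\pd M$ which are the final point of a timelike curve in $M_\ext$ that otherwise lies in $M$ and is future directed there. The {\bf\emph{past boundary}} $\pd^-M$ is defined time-dually.}
\end{Def}

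\begin{prop}[{\cite[Lemma 2.17]{Sb1}, \cite[Proposition 2.2]{Sb2}}]\label{chart}
Let $M_\ext$ be a $C^0$-extension of a globally hyperbolic spacetime $M$. Then $\pd^+M\cup\pd^-M\ne\emptyset$. About each point of $\pd^-M$ there are coordinates $z=(z^0,\bar z)\in(-\e_0,\e_0)\times(-\e_1,\e_1)^3$, in which the metric is as close as we wish to the Minkowski metric, and a Lipschitz function $\psi:(-\e_1,\e_1)^3\to(-\e_0,\e_0)$, such that
\[
V:=\{z^0>\psi(\bar z)\}\subset M,\qquad \{z^0=\psi(\bar z)\}\subset\pd^-M ,
\]
and $\pd_0=\pd/\pd z^0$ is future directed on $V$.
\end{prop}

We call this a {\bf\emph{boundary chart}}, and we call the integral curves of $\pd_0$ {\bf\emph{vertical}}. Throughout, $|\cdot|$ without a subscript is a Euclidean norm. We take the metric so close to Minkowski that $\frac12\le|\det g|^{1/2}\le2$ and
\begin{equation}\label{cone}
|X|\le 2X^0,\qquad \tfrac12|X|\le|g(X,\pd_0)|\le2|X|
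\end{equation}
for all future directed causal vectors $X$. We place the origin on the graph of $\psi$, fix $\e>0$ so that the chart contains the ball $|z|\le20\e$, and put
\[
W_r=V\cap\{|z|\le r\},\qquad r\le20\e .
\]
Since the graph of $\psi$ does not meet $M$, each $W_r$ is closed in $M$.

\subsection{Confinement of Causal Homotopies}

The next lemma is Sbierski's continuity argument for timelike homotopies (see \cite[Section 4]{Sb2} and \cite[Theorem 2.5]{GL}), with the endpoints allowed to move. This freedom will let us do without future one-connectedness.

\begin{lem}\label{confine}
Let $\sigma_s$, $s\in[s_1,s_2]$, be a continuous family of future directed, piecewise smooth causal curves in $M$, all of whose endpoints lie in $W_{4\e}$. If $\sigma_{s_1}$ lies in $V$, then so does every $\sigma_s$.
\end{lem}

\proof The set of $s$ with $\sigma_s\subset V$ is open. For such $s$, \eqref{cone} shows that $\sigma_s$ has Euclidean length at most $16\e$, and so lies in $W_{12\e}$. As $W_{12\e}$ is closed in $M$, the set is also closed. \qed

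\begin{lem}\label{equi}
Suppose $\R^2$ acts on $M$ by isometries. There is a $\kappa\in(0,\frac12)$ such that $\xi\cdot p\in V$ and $|\xi\cdot p-p|<\e/4$ whenever $p\in W_{2\e}$ and $|\xi|\le\kappa$.
\end{lem}

\proof Let $\delta=\e/40$. The set $\{z\in W_{4\e}: z^0\ge\psi+\delta\}$ is compact. Choose $\kappa$ so that each $\xi$ with $|\xi|\le\kappa$ maps this set into $V$ and moves its points by less than $\delta$. Suppose the conclusion fails for some $p$ and $\xi$. After shortening $\xi$, the path $s\mapsto s\xi\cdot p$, $0\le s\le1$, lies in $W_{3\e}$ and ends at a point $p'$ with $|p'-p|=\e/4$. Reversing the path if necessary, we may assume $z^0(p')\ge z^0(p)$.

Let $\sigma$ be the vertical segment from $p$ to $q=p+\delta\pd_0$. By Lemma \ref{confine}, applied to the curves $s\xi\cdot\sigma$, there is a causal curve in $V$ from $p'$ to $q'=\xi\cdot q$. We have $|q'-p|<2\delta$, and hence $|q'-p'|\le2\big(z^0(q')-z^0(p')\big)<4\delta$. Thus $|p'-p|<6\delta<\e/4$, a contradiction. \qed

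\section{$T^2$-Symmetric Spacetimes}\label{geometry}

Here we describe the spacetimes to be considered, derive two consequences of the energy conditions, and show that the future boundary is always empty.

\subsection{Areal and Null Coordinates}

\begin{Def}
{\rm A {\bf\emph{$T^2$-spacetime}} is the manifold $M=(0,\infty)\times(\R/\mathbb Z)^3$, with coordinates $(t,\theta,x^1,x^2)$ and a metric
\[
g=-N^2dt^2+a^2d\theta^2+h_{ij}\,\omega^i\omega^j,\qquad \omega^i=dx^i+\mathcal A^i,\qquad \det h=t^2 .
\]
Here the positive functions $N,a$, the positive definite matrix $h$ and the one-forms $\mathcal A^i$ are defined on the orbit space $\bar M=(0,\infty)\times\R/\mathbb Z$. The area $t$ increases to the future.}
\end{Def}

The slices $\Sigma_t$ of constant $t$ are compact Cauchy surfaces. On the universal cover of $\bar M$ introduce null coordinates $u,v$, increasing to the future, with $v=-u=\theta$ at $t=1$. Then
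\[
-N^2dt^2+a^2d\theta^2=-2\Omega^2du\,dv,\qquad N^2=\frac{\Omega^2}{2t_ut_v},\qquad \dvol=t\,\Omega^2\,du\,dv\,d^2x ,
\]
with $t_u,t_v>0$. Each null line meets each level of $t$ exactly once, so these levels are graphs of decreasing bijections in the $(u,v)$-plane. Consequently the range of $(u,v)$ contains any coordinate rectangle whose past and future corners it contains. The deck group is generated by $(u,v)\mapsto(u-1,v+1)$. Hence $du$, $dv$ and $\Omega$ are defined on $\bar M$, and either of the strips $0\le u<1$, $0\le v<1$ may be used to integrate over $\bar M$.

Let $L$ and $\Lb$ be the lifts of $\pd_v$ and $\pd_u$ orthogonal to the orbits, so that
\begin{equation}\label{grad}
\nabla u=-\Omega^{-2}L,\qquad \nabla v=-\Omega^{-2}\Lb .
\end{equation}
A {\bf\emph{generator}} is an integral curve of $L$, parameterized by $v$. The flow of $L$ carries orbits to orbits by translations, and so preserves $d^2x$. Along $\Lb$, with affine parameter $d\lambda=\Omega^2du$, the null second fundamental form $\chi=\frac12\pd_\lambda h$ and its trace $\vartheta=t_u/(t\Omega^2)$ satisfy the Raychaudhuri equation
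\begin{equation}\label{ray}
\pd_\lambda\vartheta=-|\chi|_h^2-\Ric(\pd_\lambda,\pd_\lambda).
\end{equation}
The same holds along $L$ with $u$ and $v$ interchanged. Define $\phi^i$ and $m$ by
\[
d\mathcal A^i=\phi^i\,\Omega^2du\wedge dv,\qquad m=h^{11}+h^{22},
\]
and note that $|\xi|^2\le m\,|\xi|_h^2$ for all $\xi\in\R^2$. With $\bar\nabla$ the connection of $\bar M$, the Kaluza--Klein formula for the Ricci tensor along the orbits is
\begin{equation}\label{KK}
h^{ik}\Ric_{kj}=-\frac1{2t}\bar\nabla^\alpha\big(t\,h^{ik}\pd_\alpha h_{kj}\big)-\frac12\phi^ih_{jk}\phi^k .
\end{equation}
Its trace reads
\begin{equation}\label{tuv}
2t_{uv}=t\,\Omega^2\big(h^{ij}\Ric_{ij}+\tfrac12|\phi|_h^2\big).
\end{equation}

\subsection{A Monotone Integral}

We will use the curvature conditions
\begin{equation}\label{EC}
\Ric(X,X)\ge0\ \text{ for all null }X,\qquad h^{ij}\Ric_{ij}\ge0 .
\end{equation}
They hold for solutions of the Einstein equations with $\Lambda\ge0$ which obey the dominant energy condition. Define
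\[
B=\frac{t^2m\,\Omega^2}{t_u},\qquad \beta(t)=\int_0^1B\big|_{\Sigma_t}\,dv=t^2\int_0^1Na\,m\,d\theta .
\]
The two expressions for $\beta$ agree because $2t_v\,dv=(a/N)\,d\theta$ on $\Sigma_t$. The second shows that $\beta$ is unchanged when the roles of $u$ and $v$ are interchanged, and that
\begin{equation}\label{mint}
\int_{\{t_1<t<t_0\}}m\,\dvol=\int_{t_1}^{t_0}\beta(t)\,\frac{dt}t .
\end{equation}

\begin{lem}\label{mono}
Assume \eqref{EC}. Then:
\begin{enumerate}
\item $B$ is nondecreasing in $u$. Hence $\beta$ is nondecreasing, and $\beta(0^+)$ exists.
\item $t_u$ is nondecreasing in $v$, and $h^{ij}\Ric_{ij}$ and $|\phi|_h^2$ are integrable over $\{t<t_0\}\subset M$ for every $t_0$.
\end{enumerate}
\end{lem}

\proof Let $J\ne0$ be a constant covector on $\R^2$ and $e=J/|J|_h$. By \eqref{ray},
\[
\pd_\lambda\log\frac{t\,|J|_h^2}{\vartheta}=\vartheta-2\chi^{ij}e_ie_j+\frac{|\chi|_h^2+\Ric(\pd_\lambda,\pd_\lambda)}{\vartheta}\ \ge\ \frac{|\chi-\vartheta\,e\otimes e|_h^2}{\vartheta}\ \ge0 .
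\]
Since $B=tm/\vartheta$, this proves (1). By \eqref{tuv}, $t_{uv}\ge0$. Integrating \eqref{tuv} in $v$ and using $t_u>0$ gives
\[
\int_{\{t<t_0\}}\big(h^{ij}\Ric_{ij}+\tfrac12|\phi|_h^2\big)\dvol\le2\int_0^1t_u\big|_{\Sigma_{t_0}}du ,
\]
which proves (2). \qed

\subsection{No Extensions in the Expanding Direction}

For $C^2$ extensions the following is due to Dafermos and Rendall \cite{DRexp}. Our proof uses a bound on the size of a graph in a boundary chart, an idea which also appears in \cite{CK}.

\begin{thm}\label{future}
Let $M$ be a $T^2$-spacetime with $\Ric(X,X)\ge0$ for all null $X$. Then $\pd^+M=\emptyset$ in every $C^0$-extension.
\end{thm}

\proof Suppose not, and take a boundary chart for the reversed time orientation. Then $t\to\infty$ along each vertical line as it approaches the graph of $\psi$. Since $V$ is simply connected, $u$ has a single-valued branch on $V$.

Follow a generator in the direction of increasing $t$ from a point $p\in W_\e$, and suppose it leaves $W_{2\e}$. It then has an initial segment $\gamma\subset W_{2\e}$ whose endpoints are at least $\e$ apart. By Lemma \ref{equi}, the translates $\xi\cdot\gamma$, $|\xi|\le\kappa$, lie in $V$ and have Euclidean length at least $\e/2$. They are disjoint and sweep out part of a level set of $u$. Each vertical line meets this hypersurface at most once, so the flux of $\pd_0$ through it is bounded by a constant depending only on the chart. By \eqref{grad} and \eqref{cone}, this flux is
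\[
\iint t\,|g(L,\pd_0)|\,dv\,d^2\xi\ \ge\ \tfrac14\pi\kappa^2\e\,t(p).
\]
Hence, when $t(p)$ is large, the generator from $p$ stays in $W_{2\e}$ forever. This applies to a nonempty open set of points $p$.

By \eqref{ray}, $t_v/(t\Omega^2)$ is nonincreasing along each generator. Since $t\to\infty$, it follows that $\int t\,\Omega^2dv=\infty$. The generators from our open set therefore sweep out infinite volume. But $W_{2\e}$ has finite volume. \qed

\section{An Obstruction to Extensions Through the Big Bang}\label{bang}

In this section we prove the following criterion.

\begin{thm}\label{criterion}
Let $M$ be a $T^2$-spacetime satisfying \eqref{EC}. If $\beta(0^+)=0$, then $M$ is $C^0$-inextendible.
\end{thm}

By Proposition \ref{chart} and Theorem \ref{future}, we may suppose that there is a boundary chart at a point of $\pd^-M$, and seek a contradiction. Along each vertical line, $\log t\to-\infty$ at the boundary. This will force the generators, on average, to spend a definite Euclidean length in the chart per unit of $\log t$. They can do so only by crossing it again and again, as they do in Misner space. We will bound the frequency of these crossings by $\beta$.

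Translation by $\e\pd_0$ maps $W_{4\e}$ into a compact subset of $V$, so we can fix $t_0$ with $t<t_0$ on $W_{4\e}$. Let $0<\delta<\e/10$.

\subsection{Generators in a Boundary Chart}

Let $\gamma:[v_1,v_2]\to W_{2\e}$ be a segment of a generator, along which $u=u_1$. Let $\sigma(\lambda)=\gamma(v_1)+\lambda\pd_0$, $0\le\lambda\le\delta$. Its projection lifts to a curve $(u(\lambda),v(\lambda))$ starting at $(u_1,v_1)$, and both coordinates are strictly increasing. Denote by $\sigma_*$ the part of $\sigma$ on which $v\le v_2$. Finally, define on $\{t\le t_0\}\subset\bar M$
\[
H(u,v)=\int_{\{u'\ge u,\ t(u',v)\le t_0\}}\big(|\phi|\,\Omega^2\big)(u',v)\,du' .
\]

\begin{lem}\label{pass}
There is a $\kappa_\delta>0$, independent of $\gamma$, such that if $z^0$ increases by $3\delta$ along $\gamma$, then
\begin{equation}\label{passineq}
(v_2-v_1)+\int_{\sigma_*}|\omega|+\int_{v_1}^{v_2}H(u_1,v)\,dv\ \ge\ \kappa_\delta .
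\end{equation}
\end{lem}

\proof The point $q=\sigma(\delta)$ lies in the compact set $\{z\in W_{3\e}:z^0\ge\psi+\delta\}$. Choose $\kappa_\delta$ with the following property: flowing along $L$ for a time in $[0,\kappa_\delta]$, and then translating by any $\xi$ with $|\xi|\le\kappa_\delta$, maps this set into $V$ and moves its points by less than $\delta$. Suppose that \eqref{passineq} fails. For $s\in[v_1,v_2]$, let $q_s$ be the point on the generator through $q$ at which $v=\max\{v(\delta),s\}$. It is reached from $q$ in time less than $\kappa_\delta$, so $q_s\in W_{4\e}$. Therefore the rectangle whose past and future corners are the projections of $\gamma(v_1)$ and $q_s$ lies in the range of $(u,v)$, and $t<t_0$ on it.

Let $\sigma_s$ be the curve which starts at $\gamma(s)$, projects to
\[
\lambda\mapsto\big(u(\lambda),\max\{v(\lambda),s\}\big),
\]
and satisfies $\omega(\sigma_s')=0$ where $v(\lambda)<s$ and $\omega(\sigma_s')=\omega(\sigma')$ where $v(\lambda)>s$. Its first part is tangent to $\Lb$, and its second part is a translate of part of $\sigma$. Thus the $\sigma_s$ form a continuous family of future directed causal curves, with $\sigma_{v_1}=\sigma$.

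The final point of $\sigma_s$ is on the orbit of $q_s$. To locate it, integrate $dx=\omega-\mathcal A$ along two paths: $\gamma|_{[v_1,s]}$ followed by $\sigma_s$, and $\sigma$ followed by the generator from $q$ to $q_s$. Their projections enclose the region $\Delta_s=\{(u(\lambda),v):v(\lambda)\le v\le s\}$. By Stokes' theorem, $\sigma_s(\delta)=\xi_s\cdot q_s$ with
\[
|\xi_s|\le\int_{\sigma_*}|\omega|+\iint_{\Delta_s}|\phi|\,\Omega^2du\,dv<\kappa_\delta .
\]
Hence $\sigma_s(\delta)\in V$ and $|\sigma_s(\delta)-\gamma(v_1)|<2\delta$. Lemma \ref{confine} now shows that $\sigma_{v_2}$ lies in $V$, so $z^0$ increases along it. This gives $z^0(\gamma(v_2))<z^0(\gamma(v_1))+2\delta$, a contradiction. \qed

\medskip

Fix $t_*\in(0,t_0)$, and let $B_*(v)$ be the restriction of $B$ to $t=t_*$, regarded as a periodic function of $v$.

\begin{lem}\label{drift}
There is a constant $C_*$, depending on $t_*$ but not on $\gamma$, such that
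\[
\Big(\int_{\sigma_*}|\omega|\Big)^2\le\frac4{t(\gamma(v_1))}\int_{v_1}^{v_2}B_*\,dv+C_*(v_2-v_1).
\]
\end{lem}

\proof Since $\sigma$ is causal and $t_uu'\le t'$,
\[
|\omega(\sigma')|^2\le m\,|\omega(\sigma')|_h^2\le2m\,\Omega^2u'v'\le2\,\frac{t'}{t^2}\,Bv' .
\]
By Lemma \ref{mono}, $B\le B_*$ where $t\le t_*$, and $B$ is bounded where $t\le t_0$. Apply the Cauchy--Schwarz inequality separately on the parts $t\le t_*$ and $t\ge t_*$ of $\sigma_*$. The integral of $t'/t^2$ is at most $1/t(\gamma(v_1))$ on the first part and at most $1/t_*$ on the second. \qed

\subsection{Proof of Theorem \ref{criterion}}

We claim that there are constants $C_\delta$, independent of $t_*$, and $C_{\delta,*}$, such that the function
\[
G=9\delta\,\frac{t_v}t+C_\delta\Big(\frac{B_*}t+H\Big)+C_{\delta,*}
\]
has the following property. For every generator, if $v_0$ is the parameter at which $t=t_0$, then
\begin{equation}\label{length}
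\int_{\bar v}^{v_0}\mathbf 1_{W_\e}|L|\,dv\le\int_{\bar v}^{v_0}G\,dv\qquad\text{for all }\bar v<v_0\text{ in its domain}.
\end{equation}

Starting from $\bar v$, go to the first point of the generator in $W_\e$. Follow it until either $t$ has doubled or $z^0$ has increased by $3\delta$, and then repeat the procedure. Each segment so obtained has Euclidean length at most $6\delta$, and so lies in $W_{2\e}$. By compactness their parameter lengths are bounded below. Thus finitely many of them, with disjoint interiors, cover the part of $[\bar v,v_0]$ spent in $W_\e$.

It suffices to check that $\int G\,dv\ge6\delta$ on each segment. If $t$ doubles, the first term of $G$ contributes $9\delta\log2>6\delta$. Otherwise one of the three terms in \eqref{passineq} is at least $\kappa_\delta/3$, so that
\[
1\le\frac3{\kappa_\delta}\int_{v_1}^{v_2}(1+H)\,dv+\frac9{\kappa_\delta^2}\Big(\int_{\sigma_*}|\omega|\Big)^2 .
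\]
Since $t\le2t(\gamma(v_1))$ on the segment, the claim now follows from Lemma \ref{drift}.

Let $T$ be large and $t_1=t_0e^{-T}$. Along a generator the weight $t_u\mathbf 1_{\{t\ge t_1\}}$ is nondecreasing, by Lemma \ref{mono}. It is therefore a positive superposition of indicator functions of intervals $[\bar v,v_0]$, and may be inserted on both sides of \eqref{length}. Integrating over all generators, we obtain
\[
I:=\int_{W_\e\cap\{t\ge t_1\}}t_u|L|\,du\,dv\,d^2x\ \le\iint_{\{t_1\le t\le t_0\}\subset\bar M}t_u\,G\,du\,dv .
\]
For the first term of $G$ we integrate first in $v$, and for the others first in $u$. This gives
\[
\iint\frac{t_ut_v}t\le T\max_{\Sigma_{t_0}}t_u,\qquad\iint\frac{t_uB_*}t=T\beta(t_*),\qquad\iint t_u\le t_0 .
\]
By Fubini's theorem, \eqref{mint} and Lemma \ref{mono}, we also have
\[
\iint t_uH\le\int_{\{t_1\le t\le t_0\}}|\phi|\,\dvol\le\big(T\beta(t_0)\big)^{1/2}\Big(\int_{\{t<t_0\}}|\phi|_h^2\,\dvol\Big)^{1/2}=O(\sqrt T).
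\]
Thus $\limsup_{T\to\infty}I/T\le C\delta+C_\delta\,\beta(t_*)$, where $C$ is independent of $\delta$ and $t_*$. Letting $t_*\to0$ and then $\delta\to0$, we find $I=o(T)$. In the same way the integral $\underline I$ of $t_v|\Lb|$ is $o(T)$.

On the other hand, \eqref{grad} and \eqref{cone} give
\[
t\,\Omega^2\,\pd_0\log t=t_u|g(L,\pd_0)|+t_v|g(\Lb,\pd_0)|\le2t_u|L|+2t_v|\Lb| .
\]
For $\bar z$ in a small closed ball about $0$, the vertical segment $\psi(\bar z)<z^0\le\e/2$ lies in $W_\e$. At its upper end $t$ is bounded below, uniformly in $\bar z$. At its lower end $t\to0$, since the segment is past inextendible in $M$. Hence, for some $c>0$,
\[
cT-C\le\int_{W_\e\cap\{t\ge t_1\}}\pd_0\log t\ \dvol\le2(I+\underline I)=o(T).
\]
This contradiction completes the proof. \qed

\medskip

\noindent{\bf Remark.} The flat Kasner metric
\begin{equation}\label{flat}
-dt^2+d\theta^2+t^2(dx^1)^2+(dx^2)^2
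\end{equation}
extends smoothly through $t=0$. For it $\beta(0^+)=1$, which is the area of a cross section of the Cauchy horizon.

\section{Vacuum Spacetimes with Twist}\label{vacuum}

Now suppose that $\Ric=\Lambda g$ with $\Lambda\ge0$. The mixed components of this equation say that the quantities $K_i=t\,h_{ij}\phi^j$ are constant \cite{BCIM}. These are the {\bf\emph{twist constants}}. This section is devoted to the following result.

\begin{thm}\label{twist}
Let $M$ be a $T^2$-spacetime with $\Ric=\Lambda g$, $\Lambda\ge0$, and $(K_1,K_2)\ne0$. Then $\beta(0^+)=0$. Consequently $M$ is $C^0$-inextendible.
\end{thm}

We show that if $\beta(0^+)>0$, then the solution, measured in scale invariant variables, tends to \eqref{flat} near some line $\theta=\text{const}$. We then show that the twist prevents this. The second step has an analogue for homogeneous spacetimes in \cite{RingBianchi}. Related scale invariant variables were used in \cite{AELU}.

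\subsection{The Equations}

A rotation of the basis of Killing fields does not change $m$, so we may assume that $K_1=0$ and $K_2=K\ne0$. Write
\[
h=t\big[e^P(dx^1+Q\,dx^2)^2+e^{-P}(dx^2)^2\big].
\]
Equation \eqref{KK} with $j=1$, combined with \eqref{tuv}, gives
\begin{equation}\label{wave}
\begin{aligned}
(tP_u)_v+(tP_v)_u&=2te^{2P}Q_uQ_v-\tfrac12K^2t^{-2}\Omega^2e^P,\\
(te^{2P}Q_u)_v+(te^{2P}Q_v)_u&=0 .
\end{aligned}
\end{equation}
We work in the coordinates $(\tau,\theta)$, where $\tau=-\log t\ge0$. Put $w=a/N$, $D=e^{-\tau}w^{-1}\pd_\theta$, and
\[
E_+=-\frac t{t_u}\pd_u=\pd_\tau+D,\qquad E_-=-\frac t{t_v}\pd_v=\pd_\tau-D .
\]
Our variables are
\begin{gather*}
\eta_\pm=1+E_\pm P,\qquad q_\pm=e^PE_\pm Q,\qquad\rho_\pm=(\eta_\pm^2+q_\pm^2)^{1/2},\\
\cK=\frac{K^2N^2e^P}{2t}>0,\qquad\cL=2\Lambda t^2N^2\ge0,\qquad S=\cK+\cL,\qquad A=tN^2e^{-P}.
\end{gather*}
The metric \eqref{flat} has $\eta_\pm=q_\pm=S=0$. Equation \eqref{tuv} says that $S=t\,t_{uv}/(t_ut_v)$. It follows that $[E_+,E_-]=(1-S)(E_+-E_-)$, or equivalently
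\begin{equation}\label{comm}
[\pd_\tau,D]=[E_\pm,D]=-(1-S)D,\qquad\pd_\tau w=-Sw .
\end{equation}
The equations \eqref{wave} become
\begin{align}
E_\mp\eta_\pm&=\tfrac12(\eta_\mp-\eta_\pm)+q_+q_-+S(\eta_\pm-1)-\cK,\label{eta}\\
E_\mp q_\pm&=\tfrac12(3q_\mp-q_\pm)-\eta_\pm q_\mp+Sq_\pm.\label{q}
\end{align}
In \eqref{ray} we have $2|\chi|_h^2=\vartheta^2\big(1+(\eta_+-1)^2+q_+^2\big)$, and likewise along $L$. Therefore
\begin{equation}\label{logs}
\begin{aligned}
E_\pm\log(t^2N^2)&=S-2+\eta_\pm-\tfrac12\rho_\pm^2,\\
E_\pm\log\cK&=S+2\eta_\pm-\tfrac12\rho_\pm^2,\\
E_\pm\log A&=S-\tfrac12\rho_\pm^2 .
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{wA}
\pd_\tau\log(wA)=-\tfrac14(\rho_+^2+\rho_-^2).
\end{equation}
For the rest of the section we assume that $\beta(0^+)>0$. The symbols $O$ and $o$ refer to the limit $\tau\to\infty$.

\subsection{Convergence to the Flat State}

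\begin{lem}\label{lines}
For all $\theta$ in a set of positive measure, the functions $\rho_\pm^2$ and $S$ are integrable in $\tau$, $S\to0$, and $w$ and $A$ have finite positive limits.
\end{lem}

\proof \emph{Step 1: $wA$ has a positive limit.} Let $\zeta=e^PQ$. Then
\[
\beta=\int_0^1w\big[A(1+\zeta^2)+2K^{-2}e^{-2\tau}\cK\big]d\theta .
\]
Using $E_\pm\zeta=(\eta_\pm-1)\zeta+q_\pm$, and writing $b=2(\zeta^2,\zeta)/(1+\zeta^2)\in\R^2$, we find
\begin{align}
\pd_\tau\log\big(wA(1+\zeta^2)\big)&=-\tfrac14\textstyle\sum_\pm|(\eta_\pm,q_\pm)-b|^2,\label{A1}\\
\pd_\tau\log\big(e^{-2\tau}w\cK\big)&=-\tfrac14\textstyle\sum_\pm|(\eta_\pm,q_\pm)-(2,0)|^2.\label{A2}
\end{align}
So both terms in the integrand are nonincreasing in $\tau$. The function $w\cK\le-\pd_\tau w$ is integrable in $\tau$, so the second term tends to $0$. Hence the first has a positive limit for all $\theta$ in a set $\Theta$ of positive measure.

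Fix $\theta\in\Theta$. By \eqref{A1}, $(\eta_\pm,q_\pm)-b$ is square integrable. Since $(\zeta,1)\cdot b=2\zeta$, the function $\nu=\sinh^{-1}\zeta$ satisfies
\[
\pd_\tau\nu=\tanh\nu+r,\qquad r\in L^2(d\tau).
\]
Suppose that $|\nu(\tau_1)|\ge2c>0$ for arbitrarily large $\tau_1$. For as long as $|\nu|\ge c$ we have
\[
|\nu(\tau)|\ge2c+(\tau-\tau_1)\tanh c-\|r\|_{L^2(\tau_1,\infty)}\sqrt{\tau-\tau_1}.
\]
If $\tau_1$ is large, this persists for all $\tau\ge\tau_1$, and so $|\nu|\to\infty$. Then $b\to(2,0)$, and \eqref{A2} gives $w\cK\to\infty$, which is impossible. Thus $\zeta\to0$. So $wA$ has a positive limit, and $\rho_\pm^2$ is integrable by \eqref{wA}.

\smallskip
\emph{Step 2: $S$ is integrable.} For any function $F$, \eqref{comm} and \eqref{logs} give
\[
\pd_\tau(wAF)\pm\pd_\theta(e^{-\tau}AF)=wA\big(E_\pm F-\tfrac12\rho_\pm^2F\big).
\]
Let $\Gamma$ be a smooth function such that $\Gamma'\le0$ is supported in $[-1,1]$ and equals $-1$ on $[-\frac12,\frac12]$. Take $F=\Gamma(\eta_\mp)$, add the two identities, and use \eqref{eta}. The linear terms of \eqref{eta} combine to $\frac12(\Gamma'(\eta_+)-\Gamma'(\eta_-))(\eta_--\eta_+)$, which is quadratically small. The terms containing $S$ and $\cK$ are nonnegative. We get
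\[
\frac d{d\tau}\int_0^1wA\big(\Gamma(\eta_+)+\Gamma(\eta_-)\big)d\theta\ \ge\int_0^1wA\Big(\tfrac12S\,\mathbf 1_{\{|\eta_+|\le1/2\}}-C(\rho_+^2+\rho_-^2)\Big)d\theta .
\]
By \eqref{wA}, the integral on the left is bounded, and $wA\rho_\pm^2$ is integrable in $(\tau,\theta)$. Therefore $S\,\mathbf 1_{\{|\eta_+|\le1/2\}}$ is integrable in $\tau$ for almost every $\theta\in\Theta$.

Fix such a $\theta$. By \eqref{logs}, $\pd_\tau\log S\ge-C(1+\rho_+^2+\rho_-^2)$, so $S\ge cS(\tau)$ on $[\tau,\tau+1]$ with $c>0$ independent of $\tau$. For large $\tau$ we have $|\eta_+|\le\frac12$ on at least half of this interval. Hence
\[
S(\tau)\le C\int_\tau^{\tau+1}S\,\mathbf 1_{\{|\eta_+|\le1/2\}} .
\]
So $S$ is integrable and tends to $0$. By \eqref{comm}, $w$ has a positive limit, and then so does $A$. \qed

\medskip

By Egorov's theorem there is a compact set $\Theta_0$ of positive measure on which the conclusions of Lemma \ref{lines} hold and $S$, $w$, $A$ converge uniformly. The limits of $w$ and $A$ are then continuous and positive on $\Theta_0$. We may assume that $0\in\Theta_0$ is a density point of $\Theta_0$. Define
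\[
y=e^\tau\int_0^\theta w\,d\theta',\qquad\cC=\{\tau\ge\tau_0,\ |y|\le2\},
\]
so that $Dy=1$. We write $\|F\|(\tau)$ for the supremum of $|F|$ over the slice of $\cC$ at time $\tau$, taken over both signs when $F=F_\pm$. We also put
\[
\bar\eta=\tfrac12(\eta_++\eta_-),\quad\hat\eta=\tfrac12(\eta_+-\eta_-),\quad\bar q=\tfrac12(q_++q_-),\quad\hat q=\tfrac12(q_+-q_-).
\]

\begin{lem}\label{uniform}
Let $\tau_0$ be large. The integral curves of $\pd_\tau$ and $E_\pm$, followed from a point of $\cC$ in the direction of decreasing $\tau$, remain in $\cC$ until $\tau=\tau_0$. Moreover $\|S\|\to0$, and $\|D^j\eta\|+\|D^jq\|\to0$ for $j=0,1,2$.
\end{lem}

\proof Since $w$ is bounded below on $\Theta_0$ and $0$ is a density point, we have $\theta=O(e^{-\tau})$ in $\cC$. Consider any region $|\theta|\le Re^{-\tau}$. Each $\theta$ in it has points of $\Theta_0$ on both sides within distance $o(e^{-\tau})$. The integral curves of $E_\pm$ have speed $|d\theta/d\tau|=e^{-\tau}/w\ge ce^{-\tau}$. So such a curve, followed in either direction from a point of the region, reaches $\{\theta\in\Theta_0\}$ within time $o(1)$. By \eqref{logs}, $E_\pm S\le S(2+S)$. It follows that $S\to0$ uniformly in the region.

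Take $\tau_0$ so that $S\le\frac14$ in $\cC$. Since $\pd_\tau y=y-\int_0^yS\,dy$, we have $\pd_\tau|y|\ge\frac32$ at $|y|=2$. This proves the first assertion.

Next, take a segment in $\cC$ of an integral curve of $E_\pm$, of $\tau$-length at most one, and prolong it at both ends until $\theta\in\Theta_0$. At both new endpoints, $A$ is within $o(1)$ of $\lim A(\cdot,0)>0$. By \eqref{logs}, the integral of $\rho_\pm^2$ over the segment is $o(1)$. When we compute $E_\mp\rho_\pm^2$ from \eqref{eta} and \eqref{q}, the terms $\eta_\pm q_+q_-$ cancel, and we are left with
\[
E_\mp\rho_\pm\le-\tfrac14\rho_\pm+\tfrac32\rho_\mp+2S .
\]
Integrating along $E_\mp$ shows that $\|\rho\|\to0$.

To estimate derivatives we use the following fact. If $\alpha\ge0$ and
\begin{equation}\label{model}
E_\mp F_\pm=\alpha F_\mp-(\alpha+\mu)F_\pm+r_\pm\quad\text{in }\cC,
\end{equation}
then integration along the characteristics and Gronwall's inequality give
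\begin{equation}\label{maxp}
\|F\|(\tau)\le e^{-\mu(\tau-\tau_0)}\|F\|(\tau_0)+\int_{\tau_0}^\tau e^{-\mu(\tau-s)}\|r\|(s)\,ds .
\end{equation}
By \eqref{comm},
\[
E_\pm D=DE_\pm-(1-S)D,\qquad E_\pm D^2=D^2E_\pm-2(1-S)D^2+(DS)D .
\]
So for $j=1,2$ the pair $D^j\eta_\pm$ satisfies \eqref{model} with $(\alpha,\mu)=(\frac12,j)$, and $D^jq_\pm$ satisfies it with $(\alpha,\mu)=(\frac32,j-1)$. The remainders consist of the commutator terms containing $S$, together with $D^j\big(q_+q_-+S(\eta_\pm-1)-\cK\big)$ and $D^j(Sq_\pm-\eta_\pm q_\mp)$ respectively. Also, by \eqref{logs},
\begin{equation}\label{DK}
D\cK=\cK\big((2-\bar\eta)\hat\eta-\bar q\hat q\big),\qquad D\cL=\cL\big((1-\bar\eta)\hat\eta-\bar q\hat q\big).
\end{equation}
Let $U_j=\|D^j\eta\|+\|D^jq\|$. We know that $U_0\to0$, and interpolation on $|y|\le2$ gives $U_1^2\le CU_0(U_0+U_2)$. For $j=2$ the remainders are therefore $o(1)(1+U_2)$, while $\mu\ge1$. By \eqref{maxp}, $U_2\to0$, and hence $U_1\to0$. \qed

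\subsection{Instability of the Flat State}

The only derivative above which is not damped is $Dq$. We now show that the single function
\[
n(\tau)=D\bar q(\tau,0)
\]
controls $q$ and the spatial variation of $\eta$. Put
\begin{gather*}
Y=\|\hat\eta\|+\|D\eta\|+\|D^2\eta\|,\qquad Z=\|q\|+\|Dq\|+\|D^2q\|,\\
Z_*(\tau)=e^{-\tau/8}+\sup_{s\ge\tau_0}e^{-|\tau-s|/8}Z(s).
\end{gather*}
Then $Z\le Z_*\to0$ and $Z_*(s)\le e^{|\tau-s|/8}Z_*(\tau)$. Consequently
\begin{equation}\label{conv}
e^{-\tau/2}+\int_{\tau_0}^\infty e^{-|\tau-s|/2}Z_*(s)^j\,ds=O\big(Z_*(\tau)^j\big),\qquad j=1,2,3 .
\end{equation}
If the integrand is multiplied by a function of $s$ tending to zero, then $O$ may be replaced by $o$.

\begin{lem}\label{mode}
We have $Y=O(Z_*^2)$ and $|n|\le Z\le C|n|+o(Z_*)$. On the line $\theta=0$,
\begin{equation}\label{neq}
\pd_\tau n=(2S-\bar\eta)\,n+O(Z_*^3),\qquad\hat q=\tfrac12n+o(Z_*).
\end{equation}
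\end{lem}

\proof By \eqref{DK}, $D^j\cK$ and $D^jS$ are $o(1)(Y+Z^2)$ for $j=1,2$. The remainders in the equations for $D\eta$ and $D^2\eta$ are thus $o(1)Y+O(Z^2)$. From \eqref{eta} we also have $\pd_\tau\hat\eta=D\bar\eta-(1-S)\hat\eta$. Together with \eqref{maxp}, this gives
\[
Y(\tau)\le Ce^{-3\tau/4}+C\int_{\tau_0}^\tau e^{-3(\tau-s)/4}\big(o(1)Y+Z^2\big)\,ds .
\]
Gronwall's inequality removes the term $o(1)Y$ at the cost of lowering the rate $\frac34$ to $\frac12$. By \eqref{conv}, $Y=O(Z_*^2)$. The remainder in the equation for $D^2q$ is now $o(1)\|D^2q\|+O(Z_*^3)$, and the same argument gives $\|D^2q\|=O(Z_*^3)$.

Adding and subtracting the equations \eqref{q}, we find
\begin{equation}\label{qq}
\begin{aligned}
\pd_\tau\bar q&=D\hat q+(1-\bar\eta+S)\bar q+\hat\eta\hat q,\\
\pd_\tau\hat q&=D\bar q-(2-\bar\eta-S)\hat q-\hat\eta\bar q .
\end{aligned}
\end{equation}
Applying $D$ and using \eqref{comm},
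\[
\pd_\tau D\bar q=(2S-\bar\eta)D\bar q+O(Z_*^3),\qquad\pd_\tau D\hat q=-(3-\bar\eta-2S)D\hat q+O(Z_*^3).
\]
The first of these is the equation for $n$, and shows that $\pd_\tau n=o(Z_*)$. The second gives $\|D\hat q\|=O(Z_*^3)$. On the line $\theta=0$, \eqref{qq} now reads
\[
\pd_\tau\bar q=(1+o(1))\,\bar q+O(Z_*^3),\qquad\pd_\tau\big(\hat q-\tfrac12n\big)=-2\big(\hat q-\tfrac12n\big)+o(Z_*).
\]
Since $\bar q$ is bounded, we may integrate the first equation back from $\tau=\infty$. We integrate the second forward from $\tau_0$. By \eqref{conv}, $\bar q=O(Z_*^3)$ and $\hat q=\frac12n+o(Z_*)$ on this line. Taylor's theorem in $y$ then gives $Z\le C|n|+o(Z_*)$. The bound $|n|\le Z$ is immediate. \qed

\medskip

The next lemma is an alternative of the kind used by Merle and Zaag \cite{MZ}: either the neutral mode dominates, or the decay is exponential.

\begin{lem}\label{alt}
Either $Z_*=O(e^{-\tau/8})$, or $Z_*=O(|n|)$.
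\end{lem}

\proof The function $e^{\tau/8}Z_*$ is nondecreasing. Suppose it tends to infinity. For large $\tau$ there is then an $s=s(\tau)$, with $s\to\infty$, such that
\[
Z_*(\tau)\le2e^{-|\tau-s|/8}Z(s).
\]
This implies $Z_*(s)\le2Z(s)$, so Lemma \ref{mode} gives $|n(s)|\ge2cZ(s)$ for a fixed $c>0$. Fix $\ell$ with $ce^{\ell/8}>2$. Since $\pd_\tau n=o(Z_*)$, for large $\tau$ we have
\[
Z(s')\ge|n(s')|\ge cZ(s)\qquad\text{whenever }|s'-s|\le\ell .
\]
If $|\tau-s|>\ell$, take $s'$ between $s$ and $\tau$ at distance $\ell$ from $s$. Then
\[
Z_*(\tau)\ge e^{-|\tau-s'|/8}Z(s')\ge\tfrac12ce^{\ell/8}Z_*(\tau),
\]
which is absurd. So $|\tau-s|\le\ell$, and $|n(\tau)|\ge cZ(s)\ge\frac12cZ_*(\tau)$. \qed

\proof[Proof of Theorem \ref{twist}.] We work on the line $\theta=0$. There $S$ and $\rho_\pm^2$ are integrable, and $\cK$, $\bar\eta$ and $n$ tend to zero. By \eqref{logs},
\begin{equation}\label{logK}
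\pd_\tau\log\cK-2\bar\eta\ \in\ L^1(d\tau).
\end{equation}

Suppose first that $Z_*=O(e^{-\tau/8})$. For large $\tau$, \eqref{eta} and Lemma \ref{mode} give
\[
\pd_\tau\bar\eta=D\hat\eta+q_+q_-+S(\bar\eta-1)-\cK\le Ce^{-\tau/4}.
\]
Since $\bar\eta\to0$, it follows that $\bar\eta\ge-4Ce^{-\tau/4}$. By \eqref{logK}, $\log\cK$ is bounded below. This contradicts $\cK\to0$.

Otherwise $Z_*=O(|n|)$, and in particular $n\ne0$ for large $\tau$. By \eqref{neq}, $|n|\le3|\hat q|$ for large $\tau$, so $n^2$ is integrable. Also by \eqref{neq},
\[
\pd_\tau\log n^2+2\bar\eta=4S+O(n^2)\ \in\ L^1(d\tau).
\]
Adding \eqref{logK}, we see that $n^2\cK$ has a positive limit. This is again a contradiction.

Hence $\beta(0^+)=0$, and Theorem \ref{criterion} applies. \qed

\section{Spacetimes with Collisionless Matter}\label{vlasov}

In this section we verify the hypothesis of Theorem \ref{criterion} for the Einstein--Vlasov system
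\[
\Ric-\tfrac12Rg+\Lambda g=\int f\,p\otimes p\,d\mu(p),\qquad\Lambda\ge0 .
\]
The integral is over the future unit timelike vectors at a point. The function $f\ge0$ is smooth, is invariant under the geodesic flow, and has compact support over each slice. The momenta $J_i=g(p,\pd_{x^i})$ are conserved along geodesics. The field equations imply \eqref{EC}, the bound $\Ric(X,X)\ge-\Lambda$ for unit timelike $X$, and
\begin{equation}\label{source}
h^{ij}\Ric_{ij}=2\Lambda+\int f\,\big(1+|J|_h^2\big)\,d\mu .
\end{equation}
The idea of using particles with small conserved momenta to exclude a horizon is due to Dafermos and Rendall \cite{DR}. They follow geodesics back from the horizon, which is not possible in a continuous extension. We use a volume comparison inside $M$ instead.

\begin{thm}\label{matter}
Let $M$ be a $T^2$-spacetime solving the Einstein--Vlasov system with $\Lambda\ge0$. Suppose $f$ is positive at every future unit normal of some slice $\Sigma=\Sigma_{t_0}$. Then $\beta(0^+)=0$. Consequently $M$ is $C^0$-inextendible.
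\end{thm}

\proof Let $k$ be the second fundamental form of $\Sigma$. We first check that $\operatorname{tr}k>\sqrt{3\Lambda}$. Since the orbits in $\Sigma$ have constant area, its scalar curvature is $-\frac14a^{-2}|\pd_\theta h|_h^2\le0$. The energy density on $\Sigma$ is positive, so the Hamiltonian constraint gives $(\operatorname{tr}k)^2-|k|_g^2>2\Lambda$. Hence $(\operatorname{tr}k)^2>3\Lambda$. We have $h^{ij}k_{ij}=1/(tN)>0$. If $\operatorname{tr}k$ were negative, we would get $a^{-2}k_{\theta\theta}<\operatorname{tr}k<0$, and so $|k|_g^2>(\operatorname{tr}k)^2$, which is not the case.

Let $c=c_0\,d\theta+J_i\,dx^i$ be a covector field on $\Sigma$ with constant coefficients. For $y\in\Sigma$, let $\gamma_{y,c}$ be the future directed unit timelike geodesic with $\gamma_{y,c}(0)=y$ whose momentum restricts to $c$ on $T_y\Sigma$. In the universal cover, near the lift of $\Sigma$, these geodesics are the gradient lines of a solution $\Phi$ of $g(\nabla\Phi,\nabla\Phi)=-1$ with $\Phi=c\cdot y$ on $\Sigma$. Choose $r>0$ so that, for all $y$ and all $|c|\le r$, we have $f(\gamma_{y,c}')\ge r$ and the expansion of this congruence at $y$ exceeds $\sqrt{3\Lambda}$. By the timelike Raychaudhuri equation, the expansion stays positive to the past until the first focal point. Up to that point, therefore, the Jacobian of $(y,s)\mapsto\gamma_{y,c}(s)$, $s\le0$, is bounded by a constant independent of $y$, $s$ and $c$.

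We claim that, for each such $c$, every point $p$ with $t(p)<t_0$ is reached by the congruence no later than the first focal point. Work in the universal cover. By global hyperbolicity, there is a causal curve $\gamma$ from $p$ to $\Sigma$ which maximizes the sum of its length and the value of $\Phi$ at its endpoint. It is a geodesic. For future causal $X$ we have $d\Phi(X)\le-|X|_g$, with equality only when $X$ is parallel to $\nabla\Phi$. Hence the last part of $\gamma$ is a gradient line, since otherwise replacing it by one would increase the sum. So $\gamma$ belongs to the congruence. Moreover, any causal curve from $p$ to a piece of a level set of $\Phi$ just below $\Sigma$ can be continued to $\Sigma$ along a gradient line. Thus $\gamma$ maximizes the length to such a piece, and so has no focal point before $p$. This proves the claim.

By the area formula, for $|c|\le r$,
\[
\int_{\{t<t_0\}}|J|_h^2\,\dvol\le C\int_\Sigma\int_{s<0}|J|_h^2\big(\gamma_{y,c}(s)\big)\,ds\,d^3y .
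\]
Now integrate over $|c|\le r$. The integral of $|J|_h^2$ over this ball is a fixed positive multiple of $m$. By Liouville's theorem, $ds\,d^3y\,d^3c=d\mu\,\dvol$. Using \eqref{source} and Lemma \ref{mono}, we obtain
\[
\int_{\{t<t_0\}}m\,\dvol\le C\int_{\{t<t_0\}}\int f\,|J|_h^2\,d\mu\,\dvol\le C\int_{\{t<t_0\}}h^{ij}\Ric_{ij}\,\dvol<\infty .
\]
By \eqref{mint}, $\beta(0^+)=0$, and Theorem \ref{criterion} applies. \qed

\section{Strong Cosmic Censorship}\label{scc}

It remains to apply these results to maximal developments. We consider smooth $T^2$-symmetric data on $T^3$, with $\Lambda\ge0$, either in vacuum or with a compactly supported distribution function. The development is {\bf\emph{polarized}} if $h$ is everywhere diagonal in some fixed basis of the Killing fields.

Apart from flat solutions whose orbits all have the same area, the maximal development is covered by areal coordinates with $t\in(t_-,\infty)$ for some $t_-\ge0$ \cite{BCIM,ARW,CI}. It is known that $t_-=0$, so that the development is a $T^2$-spacetime, in each of the following cases:
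\begin{itemize}
\item in vacuum with $\Lambda=0$ and nonzero twist, unless the solution is flat Kasner \cite[Theorem 1]{IW};
\item in vacuum with $\Lambda>0$, if the solution is not polarized \cite[Theorem 2]{Sm11};
\item whenever $f$ does not vanish identically (\cite[Theorem 1]{We} for $\Lambda=0$, and \cite[Theorem 1]{Sm11} for $\Lambda\ge0$).
\end{itemize}
Combining these facts with Theorems \ref{twist} and \ref{matter} gives our main result.

\begin{thm}\label{main}
The maximal globally hyperbolic development of smooth $T^2$-symmetric data on $T^3$ is $C^0$-inextendible in each of the following cases.
\begin{enumerate}
\item[(a)] It is vacuum with $\Lambda=0$, has nonzero twist, and is not flat Kasner.
\item[(b)] It is vacuum with $\Lambda>0$, has nonzero twist, and is not polarized.
\item[(c)] It solves the Einstein--Vlasov system with $\Lambda\ge0$, and $f$ is positive at every future unit normal of some slice of constant $t$.
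\end{enumerate}
\end{thm}

To discuss genericity we pose the data, as is customary, on a slice of constant $t$. We call $T^2$-symmetric data {\bf\emph{areal}} if they satisfy the constraints, the orbits have constant area, and $\varkappa:=h^{ij}k_{ij}>0$. We give these data the topology of uniform convergence of each derivative.

\begin{cor}\label{generic}
Let $\Lambda\ge0$. Both in vacuum and for the Einstein--Vlasov system, there is an open and dense set of areal $T^2$-symmetric data on $T^3$ whose maximal globally hyperbolic developments are $C^0$-inextendible.
\end{cor}

\proof Let $ds=a\,d\theta$, write a prime for $d/ds$, and take components in the coframe $(ds,\omega^i)$. If $\varrho$ and $\mathcal J$ are the energy and momentum densities, the constraints read
\begin{gather*}
2\varkappa\,k_{ss}+\varkappa^2-k^{ij}k_{ij}-2h^{ij}k_{si}k_{sj}-\tfrac14|h'|_h^2=2\varrho+2\Lambda,\\
\varkappa'+\tfrac12k^{ij}h_{ij}'=\mathcal J_s,\qquad -k_{si}'=\mathcal J_i .
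\end{gather*}
The component $k_{ss}$ occurs only in the first equation, and $\varkappa>0$. So any small perturbation which preserves the momentum constraints can be completed to areal data by a small change of $k_{ss}$.

In vacuum, consider the data for which the twist is nonzero and the matrices $h_{ij}(s)$ and $k_{ij}(s)$, as $s$ varies, span the space of symmetric $2\times2$ matrices. This set is open. Its members are not polarized, and in particular are not flat Kasner, so (a) or (b) applies. To see that it is dense, note first that $K_i=\pm2t\,k_{si}$, and that we may add arbitrary constants to $k_{si}$. We may also add to $k_{ij}$ any tensor which is trace free and orthogonal to $h'$. If $h'\equiv0$, this allows every trace free perturbation, and the spanning condition can be achieved. Suppose instead that $h'(s_0)\ne0$ and the spanning condition fails. Then the span is that of $h(s_0)$ and $h'(s_0)$, and any allowed perturbation which is nonzero at $s_0$ enlarges it to the whole space.

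For the Einstein--Vlasov system, consider the data for which $f>0$ at zero spatial momentum over every point. This set is open, and (c) applies. To see that it is dense, add to $f$ a small multiple of a smooth, nonnegative, compactly supported function of the squared length of the spatial momentum, positive at zero. This changes $\varrho$ but not $\mathcal J$. \qed

\medskip

\noindent{\bf Remark.} Neither hypothesis in (a) can be omitted. The extendible metric \eqref{flat} has nonzero twist with respect to the torus generated by $\pd_{x^1}+\pd_\theta$ and $\pd_{x^2}$. There are also non-flat Gowdy spacetimes which agree with \eqref{flat} near a portion of $t=0$; see \cite[Section 5]{IW}. We make no claim about genericity within the vacuum Gowdy subclass, although Theorem \ref{criterion} applies there as well.

\end{document}
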